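# Singular integrals on intrinsic Lipschitz graphs in Heisenberg groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Heisenberg Riesz transform is $L^2$-bounded on every codimension-one intrinsic Lipschitz graph in $\mathbb H^n$, $n\ge2$. More generally, smooth Calderón–Zygmund kernels with cancellation are bounded on intrinsic Lipschitz graphs of every topological dimension except $n+1$. In that dimension boundedness can fail, but it follows from the strong geometric lemma. For $n=1$ this answers a question of Chousionis, Li and Young.

## 1. Introduction

### Setting

Let $\mathbb H^n=\mathbb R^{2n}\times\mathbb R$, with
$$(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12\omega(z,z')\big),\qquad \omega(z,z')=\sum_{i=1}^n(z_iz'_{n+i}-z_{n+i}z'_i).$$
We use the dilations $\delta_r(z,t)=(rz,r^2t)$, the norm $\|(z,t)\|=(|z|^4+16t^2)^{1/4}$ and the metric $d(p,q)=\|p^{-1}q\|$. The symbol $|\cdot|$ denotes the Euclidean norm.

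For $1\le k\le n$, let $V=\mathbb R^k\times\{0\}\subset\mathbb R^{2n}$ and $W=V^\perp\times\mathbb R$. There are two ways to choose a base $\mathbb B$ and a fibre $\mathbb E$.

| Type | $(\mathbb B,\mathbb E)$ | Topological dimension | Hausdorff dimension $N$ |
|---|---|---|---|
| horizontal | $(V,W)$ | $k$ | $k$ |
| vertical | $(W,V)$ | $2n+1-k$ | $2n+2-k$ |

Every $g$ factors uniquely as $g_{\mathbb B}g_{\mathbb E}$. An *intrinsic $L$-Lipschitz graph* [FSS] is, up to a rotation by $U(n)$, a set $\Gamma=\Phi(\mathbb B)$, where $\Phi(w)=w\varphi(w)$, $\varphi:\mathbb B\to\mathbb E$, and
$$\|(p^{-1}q)_{\mathbb E}\|\le L\|(p^{-1}q)_{\mathbb B}\|\qquad(p,q\in\Gamma).$$

Let $\mathcal P$ be the family of homogeneous subgroups of the same type and dimension as $\mathbb B$. In the horizontal type these are the isotropic $k$-dimensional subspaces of $\mathbb R^{2n}$. In the vertical type they are the sets $U\times\mathbb R$ with $U$ a subspace of codimension $k$.

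A kernel $K\in C^\infty(\mathbb H^n\setminus\{0\})$ is *admissible* if
$$|\partial_z^\alpha\partial_t^lK(p)|\le C_{\alpha,l}\|p\|^{-N-|\alpha|-2l},\qquad \int_{P\cap\{r<\|p\|<R\}}K=0$$
for all $\alpha,l$, all $P\in\mathcal P$ and all $0<r<R$. The cancellation holds if $K$ is odd, $K(p^{-1})=-K(p)$, or horizontally odd, $K(-z,t)=-K(z,t)$.

We call $K$ *bounded on $\Gamma$* if the operators
$$T_\varepsilon f(p)=\int_{\Gamma\setminus B(p,\varepsilon)}K(q^{-1}p)f(q)\,d\mathcal H^N(q)$$
are bounded on $L^2(\mathcal H^N|_\Gamma)$ uniformly in $\varepsilon$. The main example is the Riesz kernel $\nabla_{\mathbb H}\|p\|^{-2n}$. It is horizontally odd and admissible in codimension one.

### Previous results

In Euclidean space, boundedness on Lipschitz graphs goes back to Calderón and to Coifman, McIntosh and Meyer [CMM]. The problem for the Heisenberg Riesz transform was first discussed by Chousionis and Mattila [CM]. To my knowledge, the best previous results are the following.

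* In codimension one, boundedness holds on intrinsic $C^{1,\alpha}$ graphs with decay at infinity, also for rougher kernels. This is due to Chousionis, Fässler and Orponen [CFO] in $\mathbb H^1$, and to Chousionis, Li and Zhang [CLZh] in step-two groups.
* In $\mathbb H^1$, Fässler and Orponen proved boundedness of the Riesz transform under a Dini condition on vertical oscillation [FO3]. They also treated horizontally odd kernels on Lipschitz flags [FO2].
* Chousionis, Li and Young [CLY2, Theorem 1.1] constructed an intrinsic Lipschitz graph in $\mathbb H^1$ on which the Riesz transform is unbounded. They asked whether condition (1.1) below restores boundedness [CLY2, Question 1.4]. They had proved (1.1) for codimension-one graphs when $n\ge2$ [CLY1].
* Hoffman and Jaye [HJ] proved the reverse implication: boundedness of a large class of singular integrals forces a square Carleson estimate for vertical $\beta$-numbers.
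* In the horizontal type, boundedness is known for $n=k=1$ [FO2] and for $C^{1,\alpha}$ curves in Carnot groups [CLZi].

### New results

**Theorem A.** *Let $\Gamma\subset\mathbb H^n$ be an intrinsic $L$-Lipschitz graph of topological dimension different from $n+1$. Every admissible kernel is bounded on $\Gamma$, with a bound depending only on $n$, $L$ and the constants $C_{\alpha,l}$.*

Write
$$\beta_q(x,r)=\inf_{g\in\mathbb H^n,\ P\in\mathcal P}\Big(r^{-N}\int_{\Gamma\cap B(x,r)}\Big(\frac{d(p,gP)}r\Big)^q d\mathcal H^N(p)\Big)^{1/q}.$$
A function $b\ge0$ on $\Gamma\times(0,\infty)$ is *Carleson* if $\int_0^R\int_{\Gamma\cap B(x_0,R)}b\,d\mathcal H^N\frac{dr}r\lesssim R^N$ for all $x_0\in\Gamma$ and $R>0$.

**Theorem B.** *Consider intrinsic Lipschitz graphs of topological dimension $n+1$ in $\mathbb H^n$, $n\ge1$.*

1. *Every admissible kernel is bounded on $\Gamma$, provided that*
$$\beta_1^2\ \text{ is Carleson.}\tag{1.1}$$
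2. *For every $n$, some smooth homogeneous horizontally odd kernel is unbounded on some such graph.*

**Corollary C.** *Let $n\ge2$ and let $\Gamma\subset\mathbb H^n$ be a codimension-one intrinsic Lipschitz graph. The Riesz transform is bounded on $\Gamma$. Every compact subset of $\Gamma$ of positive $\mathcal H^{2n+1}$-measure is non-removable for Lipschitz harmonic functions.*

The proof also gives new geometric lemmas.

**Theorem D.** *On graphs of horizontal type, $\beta_2^4$ is Carleson. On graphs of vertical type with $k<n$, $\beta_2^2$ is Carleson.*

Both statements are new for $1<k<n$. In the horizontal type, Chen, Fässler and Zambanini [CFZ] obtained the exponent $4$ for $k\in\{1,n\}$ and larger exponents otherwise, such as $32$ for $k=2$.

### Method

We start from the key idea of [CFZ]. Dorronsoro's theorem controls the horizontal part of a graph, and the contact equation and a Poincaré inequality transfer this control to the vertical part. We measure the resulting error in the *Euclidean* norm after rescaling, which is what a smooth kernel sees. The error is then square summable, even though the horizontal $\beta$-numbers need not be.

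In the vertical type we obtain the same estimate by averaging over slices, in the spirit of [O, CFZ]. In codimension one, slicing by smaller Heisenberg groups is due to [NY, CLY1].

Deducing boundedness from flatness goes back to Jones [J] and Tolsa [T]. Tolsa's orthogonality argument uses antisymmetry, which the Heisenberg Riesz kernel lacks. We replace it by redistributing the kernel among scales until each piece is, to first order, a tangential divergence along every plane.

## 2. A flatness coefficient

Implicit constants may depend on $n$, $L$ and the kernel constants. Let $e_1,\dots,e_{2n}$ be the standard basis of $\mathbb R^{2n}$, let $e_0=(0,1)$, and let $\pi(z,t)=z$. Extend $\omega$ to $\mathbb R^{2n+1}$ by ignoring $t$. The left-invariant fields are
$$X_\xi=\partial_\xi+\tfrac12\omega(p,\xi)\partial_t,\qquad [X_\xi,X_{\xi'}]=\omega(\xi,\xi')\partial_t .$$
For $1\le i\le k$ put $\xi_i=-e_{n+i}$, so that $\omega(\xi_i,z)=z_i$.

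Left translations and dilations are affine maps, and they preserve intrinsic $L$-Lipschitz graphs. Translation by $g$ acts on the base by $w\mapsto(gw)_{\mathbb B}$, which is affine and preserves Lebesgue measure. It therefore respects the *graph measure* $\mu=\Phi_\#dw$.

The map $\Phi$ is continuous, and $\|\Phi(w)\|\approx\|w\|$ if $0\in\Gamma$. Hence $\mu(B(x,r))\approx r^N$ for $x\in\Gamma$, and $\mu\approx\mathcal H^N|_\Gamma$. We work with $\mu$ from now on.

A *slope* is a linear map $a:\pi\mathbb B\to\pi\mathbb E$. Put $\Lambda_aw=w+a\pi w$ and $P_a=\Lambda_a\mathbb B$. Call $a$ *allowed* if $P_a\in\mathcal P$. This is automatic in the vertical type.

A *flat* is a coset $F=gP_a$ with $a$ allowed. It is a graph whose graph map $\Phi_F$ is a polynomial of degree at most two. The map $\pi\Phi_F$ is affine with linear part $\pi\Lambda_a$. For any $p\in F$, the graph measure of $F$ is the image of $dw$ under $w\mapsto p\,\Lambda_aw$.

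Let $\Phi_{x,r}(w)=w\varphi_{x,r}(w)$ be the graph map of $\delta_{1/r}(x^{-1}\Gamma)$. Define
$$\gamma(x,r)^2=\inf_{F\text{ flat}}\int_{\mathbb B\cap B(0,1)}|\Phi_{x,r}-\Phi_F|^2\,dw .$$
Testing with $F=\mathbb B$ gives $\gamma\lesssim1$. Consequently the infimum is attained by a flat for which $\Phi_F$ has bounded coefficients. In particular its slope satisfies $|a|\le A_0=A_0(n,L)$.

Bounded translations and dilations are Euclidean bi-Lipschitz. So, for a large constant $C_0$,
$$\gamma(x,r)\lesssim\gamma(x',r')\quad\text{if }d(x,x')\le r\text{ and }C_0r\le r'\le2C_0r.\tag{2.1}$$

In the vertical type write $z=s+y$ with $s\in V$ and $y\in V^\perp$. Flats are the sets $\{s=\ell(y)\}$ with $\ell$ affine. Thus $\gamma\approx\gamma_2$, where
$$\gamma_q(x,r)=\inf_\ell\|\varphi_{x,r}(y,t)-\ell(y)\|_{L^q(W\cap B(0,1))}.$$

Sections 4–6 prove the following criterion.

**Theorem 2.1.** *If $\gamma^2$ is Carleson, then every admissible kernel is bounded on $\Gamma$. The bound depends only on $n$, $L$, the kernel constants and the Carleson constant.*

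## 3. Geometric lemmas

For a Lipschitz map $f$ on $\mathbb R^k$ or $\mathbb H^m$ with values in a Euclidean space, let
$$\Omega_f(h,r)^2=\inf_\ell\frac1{|B(h,r)|}\int_{B(h,r)}\frac{|f-\ell|^2}{r^2}.$$
Here $\ell$ is affine, and independent of $t$ in the case of $\mathbb H^m$. Dorronsoro's theorem ([Do]; [FO1, §6] for $\mathbb H^m$), applied to a cutoff of $f-f(h_0)$, states that
$$\int_0^R\int_{B(h_0,R)}\Omega_f(h,r)^2\,dh\,\frac{dr}r\lesssim\operatorname{Lip}(f)^2\,|B(h_0,R)|.\tag{3.1}$$

**Proposition 3.1.** *In the horizontal type, $\gamma^2$ is Carleson.*

*Proof.* Write $\Phi=(u,h)$. Since $\Phi$ is Lipschitz into $(\mathbb H^n,d)$, the map $u$ is Lipschitz and
$$|h(w')-h(w)-\tfrac12\omega(u(w),u(w')-u(w))|\lesssim|w-w'|^2 .$$
So $h$ is locally Lipschitz and $dh=\frac12\omega(u,du)$ almost everywhere. By (3.1), it suffices to show that $\gamma(x,r)\lesssim\Omega_u(x_V,r)$.

Normalize to $x=0$ and $r=1$, and put $\varepsilon=\Omega_u(0,1)$. Let $c+Aw$ be the best affine approximation of $u$ in $L^2$ of the unit ball. Then $c$ and $A$ are bounded, $c\in V^\perp$, and the $V$-component of $Aw$ is $w$. After translating by $(c,0)^{-1}$ we have
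$$u=Aw+u_0,\qquad\|u_0\|_2\lesssim\varepsilon,\qquad|\nabla u_0|\lesssim1.$$
Put $\tilde h=h-\frac12\omega(Aw,u_0)$ and $\omega_{ij}=\omega(Ae_i,Ae_j)$. The contact equation gives
$$\partial_j\tilde h=\tfrac12\omega(Aw,Ae_j)+\omega(u_0,Ae_j)+\tfrac12\omega(u_0,\partial_ju_0)=\tfrac12\sum_iw_i\omega_{ij}+O(|u_0|).$$

Fix a test function $\theta$ in the unit ball with integral one. The identity $\int(\partial_j\tilde h\,\partial_i\theta-\partial_i\tilde h\,\partial_j\theta)=0$ yields $|\omega_{ij}|\lesssim\varepsilon$. Hence $\|\nabla\tilde h\|_2\lesssim\varepsilon$. By Poincaré's inequality, $\|h-c'\|_2\lesssim\varepsilon$ for a constant $c'$.

Define $\Lambda e_i=Ae_i-\frac12\sum_l\omega_{il}\xi_l$. Then $|\Lambda-A|\lesssim\varepsilon$ and
$$\omega(\Lambda e_i,\Lambda e_j)=\omega_{ij}-\tfrac12\omega_{ij}+\tfrac12\omega_{ji}=0.$$
So $w\mapsto(\Lambda w,c')$ is the graph map of a flat, and it is within $O(\varepsilon)$ of $\Phi$ in $L^2$. ∎

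**Proposition 3.2.** *In the vertical type with $k<n$, $\gamma^2$ is Carleson.*

*Proof.* Let $m=n-k$ and $Q=2m+2$, so that $N=k+Q$. Write $W=Y\times H$, where $Y=\operatorname{span}(e_{n+1},\dots,e_{n+k})$ and $H\cong\mathbb H^m$ is spanned by the remaining basis vectors of $W$. The group $H$ commutes with $V$ and $Y$. Let $\eta(p)$ and $\zeta(p)$ be the orthogonal projections of $p$ to $Y$ and $\pi H$.

Let $\nu_\Gamma$ be the image of $d\eta\,dh\,dh'$ under
$$(\eta,h,h')\mapsto(\Phi(\eta h),\Phi(\eta h')).$$
This construction commutes with left translations, and it scales by $r^{N+Q}$ under $\delta_r$. Define the midpoint defect
$$\Delta_r(p,q)=\mathbf 1_{\{d(p,q)\le r\}}\;r^{-4}\int_{-r^2}^{r^2}d\Big(\frac{p+q}2+\tau e_0,\ \Gamma\Big)^2d\tau .$$

*Step 1: one family of slices.* We claim that
$$\int_0^Rr^{-Q}\int_{B(x_0,R)\times\Gamma}\Delta_r\,d\nu_\Gamma\,\frac{dr}r\lesssim R^N.\tag{3.2}$$
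Assume $x_0=0$, so that only $|\eta|,\|h\|\lesssim R$ contribute. Fix $\eta$ and put $f(h)=\varphi(\eta h)$. Since $H$ commutes with $V$, the map $f$ is $L$-Lipschitz on $H$.

For $p=\Phi(\eta h)$ and $q=\Phi(\eta h')$ we have $d(h,h')\le d(p,q)$ and
$$\frac{p+q}2+\tau e_0=\eta\,h''\cdot\frac{f(h)+f(h')}2,\qquad h''=\frac{h+h'}2+\tau e_0 .$$
The distance from this point to $\Gamma$ is at most $|f(h)+f(h')-2f(h'')|$. This expression annihilates affine functions independent of $t$. Its mean square over $h\in B(h_0,r)$, $h'\in B(h_0,2r)$ and $|\tau|\le r^2$ is therefore $\lesssim r^2\Omega_f(h_0,Cr)^2$. Integrate in $h_0$, apply (3.1), and integrate in $\eta$ to get (3.2).

*Step 2: rotating the slices.* The cone condition gives $\|g\|\le(1+L)\|g_W\|$ for $g\in\Gamma^{-1}\Gamma$. By homogeneity and continuity, $\|g\|\le2(1+L)\|(Og)_W\|$ for all $O$ in a neighbourhood $\mathcal U$ of the identity in $U(n)$, depending only on $n$ and $L$.

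The map $w\mapsto(O\Phi(w))_W$ is then continuous, injective and proper. By invariance of domain it is onto. So the sets $O\Gamma$ are uniformly intrinsic Lipschitz graphs over $W$, and (3.2) also holds for
$$\nu=\int_{\mathcal U}(O^{-1}\times O^{-1})_\#\nu_{O\Gamma}\,dO .$$

Assume $0\in\Gamma$, and choose $C_1$ so that $\Phi(y,t)\in B(0,C_1)$ when $|y|\le3$ and $|t|\le1$. We claim that, for a small $\varepsilon_0=\varepsilon_0(n,L)<1$,
$$\mu\otimes\mu\lesssim\nu\quad\text{on}\quad\mathcal G=\{(p,q)\in(\Gamma\cap B(0,C_1))^2:\ |\eta(q-p)|<\varepsilon_0,\ |\zeta(q-p)|>1\}.\tag{3.3}$$

Fix $(p,q)\in\mathcal G$ and identify $\mathbb R^{2n}$ with $\mathbb C^k\times\mathbb C^m$. The derivative of $O\mapsto\eta(Oq-Op)$ at the identity, in the direction $\left(\begin{smallmatrix}0&B\\-B^*&0\end{smallmatrix}\right)$, is $\operatorname{Im}(B\zeta(q-p))$. It is surjective, with a uniformly bounded right inverse. By the implicit function theorem, if $\varepsilon_0$ and $\varrho$ are small, the set of $O\in\mathcal U$ with $|\eta(Oq-Op)|<\varrho$ has Haar measure $\gtrsim\varrho^k$.

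Let $p'$ be a point of any of the graphs $O\Gamma$. For $|\eta-\eta(p')|<2c\varrho$, the slice at level $\eta$ meets $B(p',\varrho)$ in $dh$-measure $\gtrsim\varrho^Q$, as one sees by translating $p'$ to the origin. Using the rotations with $|\eta(Oq-Op)|<c\varrho$, we get
$$\nu\big(B(p,\varrho)\times B(q,\varrho)\big)\gtrsim\varrho^k\varrho^{k+2Q}=\varrho^{2N}.$$
The $5r$-covering lemma and the outer regularity of $\nu$ now give (3.3).

*Step 3: from midpoints to planes.* For $g=w\cdot s$ and any $q\in\Gamma$,
$$d(q,\Phi(w))\le(1+L)\|(q^{-1}g)_W\|\lesssim d(q,g).$$
Hence $|s-\varphi(w)|\lesssim d(g,\Gamma)$.

Let $\mathcal O\subset V^\perp$ be a ball of radius $\varepsilon_0/4$ centred at a unit vector of $\pi H$, and let $I=(-1,1)$. For $|y|<1$, $b\in\mathcal O$ and $t,t'\in I$, the pair $(\Phi(y-b,t),\Phi(y+b,t'))$ lies in $\mathcal G$. Its midpoint has $W$-component $(y,t_*)$ with $t_*$ bounded. By (3.3),
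$$S^2:=\int_{|y|<1}\int_{\mathcal O}\int_{I^3}|\varphi(y-b,t)+\varphi(y+b,t')-2\varphi(y,t'')|^2\lesssim\int_{B(0,C)\times\Gamma}\Delta_C\,d\nu .$$

Let $\bar\varphi(y)$ be the mean of $\varphi(y,\cdot)$ over $I$. Fix $\theta\in C_c^\infty(\mathcal O)$ with integral one, and set
$$G(y)=\tfrac12\int\theta(b)\big(\bar\varphi(y-b)+\bar\varphi(y+b)\big)\,db .$$
Then $\|\varphi-G\|_{L^2(\{|y|<1\}\times I)}\lesssim S$. Moreover
$$\partial_i\partial_jG(y)=\tfrac12\int\partial_i\partial_j\theta(b)\big(\bar\varphi(y-b)+\bar\varphi(y+b)-2\bar\varphi(y)\big)\,db,$$
so $\|\nabla^2G\|_2\lesssim S$. Two applications of Poincaré's inequality give $\gamma(0,1)\lesssim S$.

Undoing the normalization, we obtain
$$\gamma(x,r)^2\lesssim r^{-N-Q}\int_{B(x,Cr)\times\Gamma}\Delta_{Cr}\,d\nu .$$
Fubini's theorem and (3.2) for $\nu$ finish the proof. ∎

**Proposition 3.3.** *In the vertical type, if $\beta_1^2$ is Carleson, then so is $\gamma^2$.*

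*Proof.* We first show that $\gamma_1(x,r)\lesssim\beta:=\beta_1(x,Cr)$. Normalize to $x=0$ and $r=1$. Write an optimal plane as $\{\lambda s=\alpha y+b\}$, where the matrix $(\lambda,\alpha)$ has orthonormal rows. Then $\|\lambda\varphi-\alpha y-b\|_{L^1(W\cap B(0,1))}\lesssim\beta$.

For every unit vector $v\in\mathbb R^k$ it follows that $|\alpha^*v|\lesssim\beta+|\lambda^*v|$. Since $|\alpha^*v|^2+|\lambda^*v|^2=1$, either $\beta\gtrsim1$ or $\lambda^{-1}$ is bounded. In the first case we are done. In the second, take $\ell=\lambda^{-1}(\alpha y+b)$.

We pass from $\gamma_1$ to $\gamma_2$ by the usual chaining. Let $\Gamma(x,r)=x\,\delta_r\Phi_{x,r}(W\cap B(0,1))$. Let $f_{x,r}=s-\ell(y)$ be the defining function, in the original coordinates, of a minimizer for $\gamma_1(x,r)$.

The value at $p$ of an affine function of $y$ is controlled by its $L^1$-mean over $\Gamma(p,r)$. Apply this to the differences of consecutive terms of the sequence
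$$f_{x,Cr},\ f_{p,r},\ f_{p,r/2},\ f_{p,r/4},\ \dots$$
Since $f_{p,\varrho}(p)=O(\varrho)$, we get
$$\frac{|f_{x,Cr}(p)|}r\lesssim\gamma_1(x,Cr)+\sum_{j\ge0}2^{-j}\gamma_1(p,2^{-j}r)\qquad(p\in\Gamma(x,r)).$$
By Cauchy–Schwarz,
$$\gamma(x,r)^2\lesssim\gamma_1(x,Cr)^2+\sum_{j\ge0}2^{-j}r^{-N}\int_{B(x,Cr)}\gamma_1(p,2^{-j}r)^2\,d\mu(p).$$
The right side is Carleson by Fubini's theorem. ∎

## 4. Preparing the kernel

A *bounded family* of test functions has a common compact support and uniform bounds in each $C^l$. Put $\psi^{(r)}=r^{-N}\psi\circ\delta_{1/r}$ and
$$\psi*\sigma(p)=\int\psi(q^{-1}p)\,d\sigma(q),\qquad T_{\psi,r}f=\psi^{(r)}*(f\mu),\qquad I_a(\psi)=\int_{\mathbb B}\psi(\Lambda_aw)\,dw .$$
For a fixed support, $T_{\psi,r}$ has norm $\lesssim\|\psi\|_\infty$ on every $L^p(\mu)$.

Call $\psi$ *balanced* if $\int_P\psi=0$ for all $P\in\mathcal P$. Give the horizontal coordinates weight $1$ and $t$ weight $2$. Give the operators $Z=\mathrm{Id}$, $Z=X_{e_i}$ ($i\ge1$) and $Z=\partial_t$ the weights $0$, $1$ and $2$.

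Call $\Psi$ *prepared* if it is balanced and
$$\int_{\mathbb B}q(w)\,(Z\Psi)(\Lambda_aw)\,dw=0\tag{4.1}$$
for all $a$, all these $Z$, and all monomials $q$ of ordinary degree at most $5$ with $\operatorname{wt}q\ne\operatorname{wt}Z$.

**Lemma 4.1.** *Let $(\psi_j)_{j\in\mathbb Z}$ be balanced members of a bounded family, only finitely many of them nonzero. There are prepared functions $\Psi_j$, lying in a bounded family that depends only on the first, such that $\sum_j\|\Psi_j\|_\infty<\infty$ and*
$$\sum_jT_{\psi_j,2^j}=\sum_jT_{\Psi_j,2^j}.$$

*Proof.* The operator $U\psi=\psi^{(2)}$ preserves balance. It multiplies the moment in (4.1) by $2^{\operatorname{wt}q-\operatorname{wt}Z}$. Let
$$\Theta(\lambda)=\prod_{-2\le i\le10,\ i\ne0}(1-2^{-i}\lambda)=\sum_lb_l\lambda^l .$$
Then $\Theta(U)\psi$ is prepared whenever $\psi$ is balanced.

The polynomial $\Theta$ has no zero on the unit circle. There we can expand $1/\Theta=\sum_{i\in\mathbb Z}c_i\lambda^i$, with $c_i$ decaying exponentially. Set
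$$\tilde\psi_j=\sum_ic_i\psi_{j-i},\qquad\Psi_j=\Theta(U)\tilde\psi_j.$$
Then $\sum_lb_l\tilde\psi_{j-l}=\psi_j$ and $T_{U\psi,r}=T_{\psi,2r}$. Rearranging an absolutely convergent series of operators gives the identity. ∎

Let $i$ run over the indices with $e_i\in\mathbb B$. Put $v_i=\Lambda_ae_i$ and $D_i^a=X_{v_i}$. These fields are tangent to every flat of slope $a$.

**Lemma 4.2.** *Let $\Psi$ be a prepared member of a bounded family. For allowed $a$ with $|a|\le A_0$, one can write*
$$\Psi=\sum_iD_i^a\psi_i^a+\rho^a,$$
*with $\psi_i^a$ and $\rho^a$ in a bounded family and $a\mapsto\psi_i^a$ uniformly Lipschitz into each $C^l$, so that:*

* *(a) $\rho^a$ and its gradient vanish on $P_a$;*
* *(b) $I_a(\psi_i^a)=I_a(X_\xi\psi_i^a)=0$ for all $\xi\in\mathbb R^{2n+1}$;*
* *(c) $|I_{a'}(\psi_i^a)|\lesssim|a-a'|^2$ whenever $|a'|\le A_0$.*

*Proof.* Write $\Lambda=\Lambda_a$. We have $(D_i^a\psi)\circ\Lambda=\tilde D_i(\psi\circ\Lambda)$, where $\tilde D_i=\partial_i$ in the horizontal type and $\tilde D_i=\partial_i+\frac12\omega(\Lambda w,v_i)\partial_t$ in the vertical type. Let $\mathcal M_j$ be the space of test functions on $\mathbb B$ that are orthogonal to all polynomials of degree at most $j$.

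*Step 1: inverting the divergence.* There are linear operators $B_i$ on test functions such that $B_i\mathcal M_j\subset\mathcal M_{j-2}$ and $\sum_i\tilde D_iB_if=f$ for $f\in\mathcal M_0$.

To construct them, fix $\theta\in C_c^\infty(\mathbb R)$ with integral one, and let $E_if=\theta(w_i)\int f\,dw_i$. Each $E_i$ preserves $\mathcal M_j$. Let $G_if$ be the compactly supported primitive in $w_i$ of $(\mathrm{Id}-E_i)\prod_{l<i}E_lf$. Then $G_i\mathcal M_j\subset\mathcal M_{j-1}$, and $\sum_i\partial_iG_if=f$ on $\mathcal M_0$. Take $B_i=G_i$ for $i\ge1$. In the vertical type also take $B_0=G_0-\frac12\sum_{i\ge1}\omega(\Lambda w,v_i)G_i$.

Put $f=\Psi\circ\Lambda$ and $f_\xi=(X_\xi\Psi)\circ\Lambda$. Since $\Psi$ is prepared, $f\in\mathcal M_5$. Let $g_i=B_if\in\mathcal M_3$. These will be the values of $\psi_i^a$ on $P_a$.

*Step 2: the vertical derivatives.* We choose functions $h_i$, which will be the values of $\partial_t\psi_i^a$ on $P_a$, such that
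$$h_i\text{ has vanishing moments of degrees }0\text{ and }2,\qquad f_\xi-\sum_i\omega(\xi,v_i)h_i\in\mathcal M_3\quad(\xi\in\pi\mathbb E).\tag{4.2}$$
In the horizontal type we also require $\sum_i\partial_ih_i=f_{e_0}$.

We will use the following consequence of balance. If $a+sb$ is allowed for all $s$, then differentiating $I_{a+sb}(\Psi)=0$ gives
$$\int\big(X_{bw}\Psi-\tfrac12\omega(\Lambda w,bw)\,\partial_t\Psi\big)(\Lambda w)\,dw=0 .\tag{4.3}$$

In the vertical type, take $bw=w_l\xi$ with $w_l$ a horizontal coordinate. The $\partial_t$ term integrates to zero, so $\int w_lf_\xi=0$. Together with (4.1), this gives $f_\xi\in\mathcal M_5$. Hence $h_i=\partial_tg_i$ satisfies (4.2).

In the horizontal type, (4.1) leaves only the first moments of $f_\xi$ and the second moments of $f_{e_0}$. Put $C_{il}=\int w_lf_{\xi_i}$. We apply (4.3) twice.

First, the vector $\xi'=\xi-\sum_i\omega(\xi,v_i)\xi_i$ is $\omega$-orthogonal to $P_a$. So $bw=w_l\xi'$ preserves isotropy, and
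$$\int w_lf_\xi=\sum_i\omega(\xi,v_i)C_{il}.$$
Second, let $bw=w_l\xi_j+w_j\xi_l$. The form $\omega(bw,\Lambda w')$ is symmetric and $\omega(bw,bw')=0$, so $b$ preserves isotropy. Since $\omega(\Lambda w,bw)=-2w_lw_j$, we get
$$\int w_lw_jf_{e_0}=-C_{lj}-C_{jl}.$$

Fix test functions $\chi_l$ with $\int q\chi_l=\partial_lq(0)$ for all polynomials $q$ of degree at most $5$. The second identity says that $f^*=f_{e_0}-\sum_{i,l}C_{il}\partial_i\chi_l$ lies in $\mathcal M_5$. Set
$$h_i=\sum_lC_{il}\chi_l+B_if^*.$$
Then $\sum_i\partial_ih_i=f_{e_0}$, and the first identity gives (4.2).

*Step 3: extension.* For a horizontal basis vector $e_j\in\mathbb E$, let
$$g_{ij}=B_i\Big(f_{e_j}-\sum_l\omega(e_j,v_l)h_l\Big)\in\mathcal M_1 .$$
In the horizontal type also let $g_{i0}=h_i$. The map $(w,u)\mapsto\Lambda w\cdot u$ is a polynomial diffeomorphism $\mathbb B\times\mathbb E\to\mathbb H^n$. With a fixed cutoff $\kappa$ equal to one near $0$, define
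$$\psi_i^a(\Lambda w\cdot u)=\kappa(u)\Big(g_i(w)+\sum_{e_j\in\mathbb E}u_jg_{ij}(w)\Big).$$
These formulas make sense for every slope and depend smoothly on it. This gives the boundedness and the Lipschitz dependence.

Along $P_a$ we have $\psi_i^a=g_i$, $X_{e_j}\psi_i^a=g_{ij}$ and $\partial_t\psi_i^a=h_i$. Also
$$X_{e_j}D_i^a=D_i^aX_{e_j}+\omega(e_j,v_i)\partial_t.$$
So $\sum_iD_i^a\psi_i^a$ and $\Psi$ have the same values and the same $X_{e_j}$-derivatives on $P_a$. This proves (a).

The functions $g_i$, $g_{ij}$ and $\tilde D_lg_i$ have integral zero, which proves (b).

Finally, the derivative of $a'\mapsto I_{a'}(\psi_i^a)$ at $a$ in a direction $b$ is
$$\int\Big(\sum_j(bw)_j\,g_{ij}(w)-\tfrac12\omega(\Lambda w,bw)\,h_i(w)\Big)dw.$$
Only horizontal $j$ occur here, so the integral vanishes by $g_{ij}\in\mathcal M_1$ and (4.2). Taylor's theorem gives (c). ∎

## 5. A decomposition at one scale

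Let $\mathcal X_r$ be a maximal $r$-separated subset of $\Gamma$. For $x,x'\in\mathcal X_r$, write $x\sim x'$ if $d(x,x')\le6r$. Each point has boundedly many neighbours.

**Proposition 5.1.** *Let $\Psi$ be a prepared member of a bounded family. There is a constant $M$, depending only on the family, $n$ and $L$, such that with $\gamma_x=\gamma(x,Mr)$,*
$$T_{\Psi,r}1=\sum_{x\in\mathcal X_r}(\alpha_x+\epsilon_x)\quad\text{on }\Gamma.$$
*Here $\alpha_x$ and $\epsilon_x$ are supported in $B(x,9r)$, and*
$$\int\alpha_x\,d\mu=0,\qquad\|\alpha_x\|_\infty+r\operatorname{Lip}(\alpha_x)\lesssim\gamma_x,\qquad\|\epsilon_x\|_{L^1(\mu)}\lesssim r^N\sum_{x'\sim x}\gamma_{x'}^2 .$$

*Proof.* We may take $r=1$. Choose smooth functions $\theta_x\ge0$ supported in $B(x,3)$, with bounded left-invariant derivatives, such that $\sum_x\theta_x=1$ near $\Gamma$ and $\int\theta_x\,d\mu\approx1$.

Let $B(0,R_1)$ contain the supports of all the functions in Lemma 4.2, and take $M$ much larger than $R_1+10$. Let $F_x$ be a flat realizing $\gamma(x,M)$, in the original coordinates. Denote its slope by $a_x$ and its graph measure by $\sigma_x$. Recall that $|a_x|\le A_0$, independently of $M$.

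*Step 1: local estimates.* For estimates near $x$, translate $x$ to the origin. Let $\mathfrak d$ be the Euclidean distance to $F_x$. Since $\|\Phi-\Phi_{F_x}\|_{L^2(\mathbb B\cap B(0,M))}\lesssim\gamma_x$, we have
$$\Big|\int f\,d(\mu-\sigma_x)\Big|\lesssim\gamma_x\|\nabla f\|_\infty,\qquad\int_{B(0,R_1+3)}\mathfrak d^2\,d\mu\lesssim\gamma_x^2\tag{5.1}$$
for $f$ supported in $B(0,R_1+3)$.

If $x'\sim x$, both affine maps $\pi\Phi_{F_x}$ and $\pi\Phi_{F_{x'}}$ approximate $\pi\Phi$ on the unit ball of $\mathbb B$. Hence
$$|a_x-a_{x'}|\lesssim\gamma_x+\gamma_{x'}.\tag{5.2}$$

Write $O_1(\lambda)$ for a function of norm $\lesssim\lambda$ in $L^1(\mu|_{B(x,3)})$. We have $X_\xi(\psi*\sigma)=(X_\xi\psi)*\sigma$, and $\psi*\sigma_x=I_{a_x}(\psi)$ on $F_x$. So for $\psi$ in a bounded family supported in $B(0,R_1)$, the following hold on $B(x,3)$.

* (i) $\psi*(\mu-\sigma_x)$ and its derivatives of order at most two are $O(\gamma_x)$.
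* (ii) $\psi*\mu=I_{a_x}(\psi)+O(\gamma_x+\mathfrak d)=I_{a_x}(\psi)+O_1(\gamma_x)$.
* (iii) If $I_{a_x}(\psi)=I_{a_x}(X_\xi\psi)=0$ for all $\xi$, then $\psi*\sigma_x=O(\mathfrak d^2)=O_1(\gamma_x^2)$.

Put $u_x=\Psi*(\mu-\sigma_x)$ and $m_x=\int\theta_xu_x\,d\mu$. Since $\Psi$ is prepared, (iii) gives
$$\theta_x\,(\Psi*\mu)=\theta_xu_x+O_1(\gamma_x^2).\tag{5.3}$$
The mean $m_x$ is only $O(\gamma_x)$. We show that, up to quadratic errors, it is a sum of antisymmetric fluxes between neighbours.

*Step 2: integration by parts.* Apply Lemma 4.2 with $a=a_x$. If $p_0,q_0\in F_x$ are nearest to $p$ and $q$, then $q_0^{-1}p_0\in P_a$. So (a) gives
$$|\rho^a(q^{-1}p)|\lesssim\mathfrak d(p)^2+\mathfrak d(q)^2$$
for $p\in B(x,3)$. By (5.1), both $\rho^a*\mu$ and $\rho^a*\sigma_x$ are $O_1(\gamma_x^2)$. Thus
$$u_x=\sum_iD_i^aU_i+O_1(\gamma_x^2),\qquad U_i=\psi_i^a*(\mu-\sigma_x).$$

The fields $\tilde D_i$ are divergence free, so $\int D_i^a(\theta_xU_i)\,d\sigma_x=0$. By (i) and (5.1), it follows that $\int D_i^a(\theta_xU_i)\,d\mu=O(\gamma_x^2)$. By (b) and (iii), $U_i=\psi_i^a*\mu+O_1(\gamma_x^2)$. Therefore
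$$m_x=-\sum_i\int(D_i^{a_x}\theta_x)\,(\psi_i^{a_x}*\mu)\,d\mu+O(\gamma_x^2).$$

*Step 3: fluxes.* Define
$$J_{xx'}(a)=\sum_i\int\big(\theta_xD_i^a\theta_{x'}-\theta_{x'}D_i^a\theta_x\big)\,(\psi_i^a*\mu)\,d\mu=-J_{x'x}(a).$$
This vanishes unless $x\sim x'$. Since $\sum_{x'}\theta_{x'}=1$ near $\Gamma$, Step 2 and (ii) give
$$m_x=\sum_{x'}J_{xx'}(a_x)+O(\gamma_x^2),\qquad|J_{xx'}(a_x)|\lesssim\gamma_x .\tag{5.4}$$
We claim that
$$|J_{xx'}(a_x)-J_{xx'}(a_{x'})|\lesssim\lambda^2,\qquad\lambda=\gamma_x+\gamma_{x'}.\tag{5.5}$$

Write $a=a_x$ and $a'=a_{x'}$. Replacing $D_i^a$ by $D_i^{a'}$ costs $O(\lambda^2)$, by (5.2) and because $\psi_i^a*\mu=O_1(\gamma_x)$. Next, $\psi_i^{a'}-\psi_i^a$ is $\lambda$ times a member of a bounded family. So (ii), (b) and (c) give
$$(\psi_i^{a'}-\psi_i^a)*\mu=I_a(\psi_i^{a'})+O_1(\lambda^2)=O_1(\lambda^2).$$
This proves (5.5).

*Step 4: regrouping.* Let $b_x=\theta_x/\int\theta_x\,d\mu$, and set
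$$\alpha_x=\theta_xu_x-m_xb_x+\tfrac12\sum_{x'}J_{xx'}(a_x)(b_x-b_{x'}).$$
By (i) and (5.4), this function has the stated support, mean and bounds. Antisymmetry gives
$$\sum_x\alpha_x=\sum_x\theta_xu_x-\sum_x\Big(m_x-\tfrac12\sum_{x'}\big[J_{xx'}(a_x)+J_{xx'}(a_{x'})\big]\Big)b_x .$$
By (5.4) and (5.5), the coefficient of $b_x$ is $O(\sum_{x'\sim x}\gamma_{x'}^2)$. Let $\epsilon_x$ be this multiple of $b_x$ plus the error in (5.3). ∎

## 6. Proofs of the main results

**Proof of Theorem 2.1.** Choose $\kappa\in C_c^\infty((\frac12,2))$ with $\sum_j\kappa(2^{-j}s)=1$ for $s>0$. For $j$ in an arbitrary finite set of integers, let
$$\psi_j(p)=\kappa(\|p\|)\,2^{jN}K(\delta_{2^j}p),$$
and let $\psi_j=0$ otherwise. These functions are balanced and lie in a bounded family. Sharp and smooth truncations differ by at most a multiple of the maximal function. So it suffices to bound $T=\sum_jT_{\psi_j,2^j}$ independently of the finite set.

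The kernel of $T$ satisfies the standard size and Hölder estimates uniformly. By the $T1$ theorem on spaces of homogeneous type [DJS, Ch], it suffices to bound $T1$ and $T^*1$ in $\mathrm{BMO}(\mu)$ and to verify weak boundedness.

By Lemma 4.1, $T=\sum_jT_j$, where $T_j=T_{\Psi_j,2^j}$ and the $\Psi_j$ are prepared. We claim that for every ball $B=B(x_0,R)$ centred on $\Gamma$,
$$\int_B\Big|\sum_{2^j\le R}T_j1\Big|\,d\mu\lesssim R^N.\tag{6.1}$$
The series converges uniformly, so it suffices to treat finite partial sums.

Apply Proposition 5.1 at each scale. Only the points of $\mathcal X_{2^j}\cap B(x_0,10R)$ contribute. By (2.1) and the Carleson hypothesis,
$$\sum_{2^j\le R}\ \sum_{x\in\mathcal X_{2^j}\cap B(x_0,10R)}\gamma(x,M2^j)^2\,2^{jN}\lesssim R^N.\tag{6.2}$$
This bounds the total contribution of the terms $\epsilon_x$.

Let $\alpha_x$ and $\alpha_{x'}$ belong to scales $r\le r'$, and suppose their supports meet. The first has mean zero and the second is Lipschitz, so
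$$|\langle\alpha_x,\alpha_{x'}\rangle|\lesssim\frac r{r'}\,r^N(\gamma_x^2+\gamma_{x'}^2).$$
For fixed scales, each $x$ interacts with $O(1)$ points $x'$, and each $x'$ with $O((r'/r)^N)$ points $x$. Summing and using (6.2) gives $\|\sum\alpha_x\|_2^2\lesssim R^N$. Cauchy–Schwarz now proves (6.1).

For $2^j>R$, the function $T_j1$ oscillates on $B$ by $O(R/2^j)$. Together with (6.1), this bounds $T1$ in BMO. The adjoint kernel $\overline{K(-p)}$ is also admissible, so the same holds for $T^*1$.

For weak boundedness, let $f$ and $g$ be supported in $B$, bounded by $1$, and $\tau$-Hölder with constant $R^{-\tau}$. Then
$$|T_jf-f\,T_j1|\lesssim(2^j/R)^\tau\quad(2^j\le R),\qquad|T_jf|\lesssim(R/2^j)^N\quad(2^j>R).$$
By (6.1), $|\langle Tf,g\rangle|\lesssim R^N$, as required. ∎

**Proof of Theorems A and B(1).** Topological dimension $n+1$ is exactly the vertical type with $k=n$. Combine Theorem 2.1 with Propositions 3.1 and 3.2 for Theorem A, and with Proposition 3.3 for Theorem B(1). ∎

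**Proof of Theorem B(2).** By [CLY2, Theorem 1.1], there are a codimension-one intrinsic Lipschitz graph $\Gamma_1\subset\mathbb H^1$ and a component $K_1$ of the Riesz kernel that is unbounded on $\Gamma_1$. This settles $n=1$.

For $n\ge2$, identify $\mathbb H^1$ with $\operatorname{span}(e_1,e_{n+1},e_0)$ and write $p=(p_1,z')$ with $z'\in\mathbb R^{2n-2}$. Let $Y'=\operatorname{span}(e_{n+2},\dots,e_{2n})$. It is abelian and commutes with $\mathbb H^1$. So $\Gamma=\Gamma_1\times Y'$ is an intrinsic Lipschitz graph of vertical type with $k=n$, and its graph measure is a product.

Take an even $\theta\in C_c^\infty(\mathbb R^{2n-2})$ with $\int_{Y'}\theta=1$, and put
$$K(p_1,z')=K_1(p_1)\,\|p_1\|^{1-n}\,\theta(z'/\|p_1\|),$$
extended by zero where $p_1=0$. This kernel is smooth away from the origin, horizontally odd, and homogeneous of degree $-(n+2)$. On its support $\|p\|\approx\|p_1\|$. So we may truncate by $\|p_1\|\ge\varepsilon$ at the cost of a maximal function.

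Suppose $K$ were bounded on $\Gamma$. Test the truncations on $f\otimes\mathbf 1_{\{|y'|<\varrho\}}$ and $g\otimes\mathbf 1_{\{|y'|<\varrho\}}$, with $f,g\in C_c(\Gamma_1)$. Divide by $\varrho^{n-1}$ and let $\varrho\to\infty$. It follows that $K_1$ is bounded on $\Gamma_1$, a contradiction. ∎

**Proof of Corollary C.** The first statement is a case of Theorem A. For the second we use the following theorem of [CLZh, §§1, 5], proved in [CFO] for $n=1$. Suppose a nonzero Radon measure $\sigma$ satisfies $\sigma(B(p,r))\lesssim r^{2n+1}$, its support has locally finite $\mathcal H^{2n+1}$-measure, and the Riesz transform is bounded on $L^2(\sigma)$. Then its support is non-removable. Apply this to the restriction of $\mathcal H^{2n+1}$ to the given compact set. ∎

**Proof of Theorem D.** In the vertical type, $\beta_2(x,r)\lesssim\gamma(x,Cr)$. In the horizontal type, $d(p,q)\lesssim|p-q|^{1/2}$ on bounded sets, so $\beta_2(x,r)^4\lesssim\gamma(x,Cr)^2$. Apply Propositions 3.1 and 3.2. ∎

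## References

[CFZ] Y. Chen, K. Fässler, K. Zambanini, *On low-dimensional uniform rectifiability in Heisenberg groups – Part 2*, arXiv:2608.30269.

[CFO] V. Chousionis, K. Fässler, T. Orponen, *Boundedness of singular integrals on $C^{1,\alpha}$ intrinsic graphs in the Heisenberg group*, Adv. Math. 354 (2019).

[CLY1] V. Chousionis, S. Li, R. Young, *The strong geometric lemma for intrinsic Lipschitz graphs in Heisenberg groups*, arXiv:2004.11447.

[CLY2] V. Chousionis, S. Li, R. Young, *The Riesz transform on intrinsic Lipschitz graphs in the Heisenberg group*, arXiv:2207.03013.

[CLZh] V. Chousionis, S. Li, L. Zhang, *Singular integrals on $C^{1,\alpha}$ intrinsic graphs in step 2 Carnot groups*, arXiv:2503.09779.

[CLZi] V. Chousionis, S. Li, S. Zimmerman, *Singular integrals on $C^{1,\alpha}$ regular curves in Carnot groups*, arXiv:1912.13279.

[CM] V. Chousionis, P. Mattila, *Singular integrals on self-similar sets and removability for Lipschitz harmonic functions in Heisenberg groups*, arXiv:1012.2281.

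[Ch] M. Christ, *A $T(b)$ theorem with remarks on analytic capacity and the Cauchy integral*, Colloq. Math. 60/61 (1990).

[CMM] R. Coifman, A. McIntosh, Y. Meyer, *L'intégrale de Cauchy définit un opérateur borné sur $L^2$ pour les courbes lipschitziennes*, Ann. of Math. 116 (1982).

[DJS] G. David, J.-L. Journé, S. Semmes, *Opérateurs de Calderón–Zygmund, fonctions para-accrétives et interpolation*, Rev. Mat. Iberoamericana 1 (1985).

[Do] J. R. Dorronsoro, *A characterization of potential spaces*, Proc. Amer. Math. Soc. 95 (1985).

[FO1] K. Fässler, T. Orponen, *Dorronsoro's theorem in Heisenberg groups*, Bull. Lond. Math. Soc. 52 (2020).

[FO2] K. Fässler, T. Orponen, *Singular integrals on regular curves in the Heisenberg group*, arXiv:1911.03223.

[FO3] K. Fässler, T. Orponen, *Riesz transform and vertical oscillation in the Heisenberg group*, Anal. PDE 16 (2023).

[FSS] B. Franchi, R. Serapioni, F. Serra Cassano, *Intrinsic Lipschitz graphs in Heisenberg groups*, J. Nonlinear Convex Anal. 7 (2006).

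[HJ] J. Hoffman, B. Jaye, *On singular integrals and quantitative rectifiability in parabolic space and the Heisenberg group*, arXiv:2510.26934.

[J] P. W. Jones, *Square functions, Cauchy integrals, analytic capacity, and harmonic measure*, Lecture Notes in Math. 1384 (1989).

[NY] A. Naor, R. Young, *Vertical perimeter versus horizontal perimeter*, Ann. of Math. 188 (2018).

[O] T. Orponen, *An integral geometric approach to Dorronsoro estimates*, Int. Math. Res. Not. (2021).

[T] X. Tolsa, *Uniform rectifiability, Calderón–Zygmund operators with odd kernel, and quasiorthogonality*, Proc. Lond. Math. Soc. 98 (2009).
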